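\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dirac}{\boldsymbol{\delta}}
\newcommand{\dist}{\operatorname{dist}}

\title{Free energy and nematic order of thin self-avoiding wormlike chains}
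\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the free energy of a self-avoiding wormlike chain of thickness $\eps$ packed into a large box with length $c/\eps$ per unit volume. For every $c>0$, its limit as $\eps\to0$ is the convex envelope of the free energy predicted by Khokhlov and Semenov in 1981. The limit has a first order transition, and typical configurations are locally isotropic below it and locally ordered above it. The main ingredients are a comparison of the hard core with a soft energy, obtained by conditioning on the chain with a time lag, and a stability estimate for the variational problem.
\end{abstract}

\maketitle

\section{Introduction}
The wormlike chain of Kratky and Porod \cite{KP49} is the standard model of a stiff polymer. It is a unit speed curve $\gamma$ in $\R^3$ whose tangent $u=\gamma'$ is a Brownian motion on the sphere $\Sp$. We take the generator of $u$ to be $\frac12\Delta$, so that the persistence length is $1$. Call the chain \emph{$\eps$-self-avoiding} if
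\[ |\gamma(s)-\gamma(t)|>\eps \qquad\text{whenever } |s-t|\ge 2\eps. \]
Suppose that such a chain is packed into a large box, with length $c/\eps$ per unit volume. How unlikely is this event, and how does the chain arrange itself when it occurs?

Flory \cite{Flo56} predicted that stiffness and excluded volume alone force long polymers to align at high concentration. Khokhlov and Semenov \cite{KS81} made this quantitative for long thin wormlike chains, by adapting Onsager's theory of rigid rods \cite{Ons49}. Their formula has two terms. Let $\sigma$ be the uniform probability measure on $\Sp$, and suppose that the tangents have density $f$ with respect to $\sigma$. The first term is the entropic cost of producing $f$. The second is the expected number of collisions, which is the cost of having no collision if their number is Poisson. The predicted free energy per unit length is
\begin{equation}\label{eq:KS}
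 \varphi(c)=\min_f\left\{\frac18\int\frac{|\nabla f|^2}{f}\,d\sigma+c\iint|u\times v|\,f(u)f(v)\,d\sigma(u)\,d\sigma(v)\right\}.
\end{equation}
This formula underlies the theory of polymer liquid crystals; see the survey \cite{Odi86}. Numerical minimization \cite{VO88,Che93} gives an isotropic and a nematic phase which coexist at $c\approx6.5$ and $c\approx7.0$.

Two difficulties stand in the way of a proof. First, every persistence length of the chain has a number of potential collisions of order $c$, so there is no small parameter in which to expand. One has to exclude fine structures, such as layers or bundles, which might avoid collisions more cheaply than the Poisson estimate suggests. Second, the object is a single self-avoiding path at positive density. Its pieces cannot be inserted or resampled independently, and a growing chain can trap itself.

The rigorous work closest to this problem concerns rigid particles. Orientational order has been proved for hard rods on the square lattice by Ioffe, Velenik and Zahradn\'ik \cite{IVZ06} and by Disertori and Giuliani \cite{DG13}; see He \cite{He26} for a quantitative version. For rods with continuous orientations, Onsager's functional has been studied by cluster expansion methods \cite{PVZ17,JKT23}. For polymers, caution is in order, since Flory's own approximation violates exact bounds on the lattice \cite{GG81}.

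Formulas of the same shape appear in the study of lower tails for product measures. Kozma and Samotij \cite{KS23} proved a mean field formula by conditioning to create approximate independence. Kwan and Pham \cite{KP26} recently treated the critical regime, where the rate is an entropy plus a Poisson term, as in \eqref{eq:KS}. These theorems concern random subsets of a finite set, and do not apply to a connected chain. We are not aware of a previous proof of \eqref{eq:KS} at any positive concentration.

\subsection{Main Results}
Let $\Pi$ be the law of the chain started from Lebesgue measure on $\R^3$, with a uniform initial tangent. Fix $c>0$, and set
\[ \Lambda=[0,R]^3,\qquad T=cR^3/\eps,\qquad \cS=\{\gamma|_{[0,T]}\text{ lies in $\Lambda$ and is $\eps$-self-avoiding}\}. \]
Let $F(c)=c\varphi(c)$ be the predicted free energy per unit volume. Write $F^*(\lambda)=\sup_{c\ge0}(\lambda c-F(c))$, and let $F^{**}$ be the convex envelope of $F$. Our first result says that the Khokhlov--Semenov theory, completed by the common tangent construction, is exact at all concentrations.

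\begin{theorem}\label{thm:free}
For every $c>0$,
\[ -\frac{\eps}{R^3}\log\Pi(\cS)\longrightarrow F^{**}(c)\qquad\text{as $\eps\to0$ and $R\to\infty$}. \]
\end{theorem}

\begin{remark}
No relation between $\eps$ and $R$ is assumed. In particular the infinite volume limit may be taken first, as in the theorem of Lebowitz and Penrose for Kac potentials \cite{LP66}.
\end{remark}

To describe typical configurations, fix a smooth probability density $\chi_1$ supported in the unit ball, and for $\eta\le1$ let $\chi=\eta^{-3}\chi_1(\cdot/\eta)$. The tangents of the chain near a point $x$ are recorded by the following measure on $\Sp$, where $\dirac_u$ is the point mass at $u$:
\begin{equation}\label{eq:local}
 m_x=\eps\int_0^T\chi(x-\gamma(t))\,\dirac_{u(t)}\,dt.
\end{equation}
Its total mass $|m_x|$ is the local concentration. On $\cS$ it vanishes outside $\Lambda'=[-1,R+1]^3$. For $\lambda>0$, let $\cM_\lambda$ be the set of measures $c'f\sigma$ such that $c'$ attains $F^*(\lambda)$ and $f$ attains $\varphi(c')$. These are the predicted phases at chemical potential $\lambda$. Distances between measures are taken in the bounded Lipschitz norm.

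\begin{theorem}\label{thm:structure}
Let $c,\zeta>0$, and let $\lambda$ be the slope of a supporting line of $F^{**}$ at $c$. There are $\beta_0,\eta_0>0$ such that for each $\eta\le\eta_0$, all sufficiently small $\eps$ and all sufficiently large $R$,
\[ \Pi\left(\int_{\Lambda'}\dist(m_x,\cM_\lambda)\,dx\ge\zeta R^3\ \middle|\ \cS\right)\le e^{-\beta_0R^3/\eps}. \]
\end{theorem}

The third result identifies the transition. Write $Q(m)=\iint|u\times v|\,dm(u)\,dm(v)$. The ratio $Q(m)/|m|^2$ equals $\pi/4$ when $m$ is isotropic and $0$ when $m$ is aligned along one axis.

\begin{theorem}\label{thm:transition}
There are constants $0<c_I<c_N$ and $q_0<\pi/4$, with $c_I<24/\pi$, for which the following hold. Let $\lambda_*=\pi c_I/2$.
\begin{enumerate}
\item $F^{**}(c)=\pi c^2/4$ for $c\le c_I$, and $F^{**}$ is affine with slope $\lambda_*$ on $[c_I,c_N]$.
\item If $0<\lambda<\lambda_*$, then $\cM_\lambda=\{(2\lambda/\pi)\sigma\}$.
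\item If $\lambda\ge\lambda_*$, then every $m\in\cM_\lambda$ other than $c_I\sigma$ has $Q(m)\le q_0|m|^2$. The set $\cM_{\lambda_*}$ contains $c_I\sigma$, and the least mass of its other elements is $c_N$.
\item $\max_{m\in\cM_\lambda}Q(m)/|m|^2\to0$ as $\lambda\to\infty$.
\end{enumerate}
\end{theorem}

Since $\int|m_x|\,dx=cR^3$, Theorems \ref{thm:structure} and \ref{thm:transition} give the following picture. For $c<c_I$ the chain is homogeneous and isotropic. For $c>c_I$ it is orientationally ordered in a positive fraction of the box, and for $c_I<c<c_N$ another positive fraction remains isotropic. For large $c$ it is nearly aligned along a local axis almost everywhere in the box.

These statements concern the limit $\eps\to0$, and the order they provide is local. We leave two stronger statements open.

\begin{question}
Does the free energy have an affine piece for each fixed, sufficiently small $\eps$?
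\end{question}

\begin{question}
At high concentration, does the local axis remain correlated over arbitrarily long distances?
\end{question}

\subsection{Proof Overview}
For the upper bound on $\Pi(\cS)$ we reveal the chain in short steps. The chance of a collision in the next step depends on the microscopic position of the tip, and cannot be computed. However, if we condition on the chain only up to a slightly earlier time, then the tip has a continuous density. On small scales it is then approximately independent of the obstacles. Sums of such lagged conditional expectations are accurate up to an event of probability $e^{-AT}$, where $A$ is as large as we like if the lag is short.

We use this principle to show that few segments of the chain are shielded by earlier ones, and again to replace the collision rate by a smooth function of the measures $m_x$. The replacement survives any bounded tilt of the tangent process, so the cost of collisions adds to the entropic cost. Finally, a stability estimate for the variational problem turns the bound into a statement about typical structure. This last step is of the kind used for lower tails of random graphs by Chin \cite{Chi25}.

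For the lower bound we first place many independent strands of a large fixed length. A greedy argument in the style of Shearer \cite{She83} shows that they avoid each other with at least the Poisson probability. The ends of the strands protrude into nearly empty corridors, where the local lemma joins them into one chain at negligible cost.

\subsection{Organization}
Section \ref{sec:prelim} collects notation and basic estimates. Section \ref{sec:soft} compares the hard core with a soft energy. Section \ref{sec:var} treats the variational problem and proves Theorem \ref{thm:transition}. Section \ref{sec:lower} contains the construction for the lower bound. Theorems \ref{thm:free} and \ref{thm:structure} are proved in Section \ref{sec:main}, and Section \ref{sec:discussion} comments on chains of bounded length.

\section{Preliminaries}\label{sec:prelim}
The letter $C$ denotes a constant which may change from line to line. It is absolute unless we say otherwise.

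\begin{definition}[Functionals]
For a signed measure $m$ on $\Sp$, let $\|m\|$ be the supremum of $\int g\,dm$ over $1$-Lipschitz functions with $|g|\le1$. For finite positive measures, set
\[ Q(m,m')=\iint|u\times v|\,dm(u)\,dm'(v),\qquad q(m)=\min_vQ(\dirac_v,m). \]
Set $I(m)=\frac12\int|\nabla\sqrt f|^2d\sigma$ if $m=f\sigma$ with $\sqrt f\in H^1$, and $I(m)=\infty$ otherwise. We identify a density with its measure.
\end{definition}

The functional $I$ is convex, lower semicontinuous and homogeneous of degree one. Thus $F(c)=\min_{|m|=c}(I(m)+Q(m))$, and $\cM_\lambda$ is the set of maximizers of $\lambda|m|-I(m)-Q(m)$.

\begin{definition}[Truncated energy]
For $M\ge1$, let $W_M(m)=\min\{Q(m),Mq(m)\}$.
\end{definition}

Since $Q(m)\ge|m|q(m)$, we have $W_M=Mq$ on $\{|m|\ge M\}$. On $\{|m|\le M\}$ both $Q$ and $Mq$ are $2M$-Lipschitz. Hence $W_M$ is $2M$-Lipschitz with respect to $\|\cdot\|$.

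\begin{definition}[Free chain]
The process $X_t=(\gamma(t),u(t))$ is a diffusion on $\R^3\times\Sp$ with generator $u\cdot\nabla_y+\frac12\Delta_u$. Its law from the state $z=(y,u)$ is $\Pb_z$. We write $dz=dy\,d\sigma(u)$, so that $\Pi=\int\Pb_z\,dz$. A \emph{test function} is a smooth compactly supported function $\psi$ on $\R^3\times\Sp$. By It\^o's formula,
\[ \cE_t(\psi)=\exp\left(\psi(X_t)-\psi(X_0)-\int_0^t\Big(u\cdot\nabla_y\psi+\tfrac12\Delta_u\psi+\tfrac12|\nabla_u\psi|^2\Big)(X_s)\,ds\right) \]
is the stochastic exponential of a martingale with quadratic variation $\int_0^t|\nabla_u\psi|^2(X_s)\,ds$.
\end{definition}

The law of the chain is invariant under Euclidean motions. The measure $\Pi$ is stationary, and it is invariant under reversing the curve, which replaces $u$ by $-u$.

\begin{lemma}\label{lem:density}
For $t>0$ the process $X$ has a bounded, uniformly continuous transition density $p_t(z,z')$, and $\|p_t\|_\infty$ is nonincreasing in $t$. There are $t_0,p_0>0$ such that $p_{t_0}(z,z')\ge p_0$ whenever the positions of $z$ and $z'$ are within distance $3$.
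\end{lemma}
\begin{proof}
The Laplacian is the sum of the squares of the three rotation fields. Their first brackets with $u\cdot\nabla_y$ span the spatial directions orthogonal to $u$, and their second brackets span $u\cdot\nabla_y$. By H\"ormander's theorem, in the form given in \cite{IK74}, there is a jointly smooth transition density. It is translation invariant and vanishes for displacements larger than $t$, so it is bounded and uniformly continuous. The Chapman--Kolmogorov equation gives the monotonicity.

Choose nonempty open sets $O,O'$ with $p_1$ bounded below on $O\times O'$. For a large fixed $t$, every state positioned in $B(0,3)$ is joined by $C^1$ curves of length $t$ to $O$ and to the reversal of $O'$. Spherical Brownian motion has full support. Reversal and the Chapman--Kolmogorov equation therefore give $p_{2t+1}(z,z')>0$ for any two such states. Compactness completes the proof.
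\end{proof}

Two curves \emph{collide} if their distance is at most $\eps$. Let $V(\Gamma,\Gamma')$ be the volume of the set of $y\in\R^3$ for which $y+\Gamma$ collides with $\Gamma'$. The next lemma is Onsager's excluded volume calculation for curves which are only $C^1$.

\begin{lemma}\label{lem:volume}
\leavevmode
\begin{enumerate}
\item[(a)] If $\Gamma,\Gamma'$ have lengths at most $a,a'$, where $a,a'\ge\eps$, then $V(\Gamma,\Gamma')\le C\eps aa'$. Consequently
\[ \Pb_z(\gamma[t,t+a]\text{ collides with }\Gamma')\le C\|p_t\|_\infty\,\eps aa'. \]
\item[(b)] Let $\Gamma,\Gamma'$ be $C^1$ curves with lengths in $[(1-\theta)\delta,\delta]$, whose tangents stay within $\theta$ of $u$ and $v$ respectively. If $\eps\le\theta\delta$, then
\[ V(\Gamma,\Gamma')=2\eps\delta^2\big(|u\times v|+O(\sqrt\theta)\big). \]
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), cover the curves by $O(a/\eps)$ and $O(a'/\eps)$ balls of radius $\eps$. The probability bound follows by the Markov property at time $t$.

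For (b) we may assume that $\theta$ is small. We need the volume of the $\eps$-neighborhood of the surface $\Sigma=\{\Gamma'(t)-\Gamma(s)\}$. Its parametrization differs from an affine map with linear part $tv-su$ by a $2\theta$-Lipschitz map. The least singular value of the linear part is at least $|u\times v|/\sqrt2$.

Suppose $|u\times v|\ge\sqrt\theta$. Then $\Sigma$ is a graph with Lipschitz constant $O(\sqrt\theta)$ over a subset of the plane spanned by $u$ and $v$. This subset lies within $O(\theta\delta)$ of a parallelogram of area $\delta^2(|u\times v|+O(\theta))$. By degree theory, it contains all points of the parallelogram farther than $C\theta\delta$ from the boundary. A normal line meets the neighborhood of $\Sigma$ in length at most $2\eps(1+O(\sqrt\theta))$, and in length at least $2\eps$ if it meets $\Sigma$. Integrating over normal lines gives the claim.

Suppose $|u\times v|<\sqrt\theta$. After reversing $\Gamma$ if necessary, $|u-v|\le2\sqrt\theta$. The parameter rectangle lies within distance $\eps$ of $O(\delta/\eps)$ segments parallel to $(1,1)$, and the image of each has length $O(\sqrt\theta\delta)$. The volume is therefore $O(\frac\delta\eps\cdot\eps^2(\sqrt\theta\delta+\eps))=O(\sqrt\theta\eps\delta^2)$.
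\end{proof}

Letting $\eps\to0$ in (a), we see that at positive times the free chain almost surely misses any given rectifiable curve. By the Markov property at rational times, it is almost surely a simple curve.

Finally, we record a lagged form of the Azuma--Hoeffding inequality.

\begin{lemma}\label{lem:lag}
Let $(\cF_n)$ be a filtration, and let $\xi_n$ be $\cF_{n+1}$-measurable with $|\xi_n|\le B$. For $k\ge1$ and $a>0$,
\[ \Pb\Big(\sum_{k\le n<N}\big(\xi_n-\E[\xi_n\mid\cF_{n-k}]\big)\ge aN\Big)\le\exp\Big(-\frac{a^2N}{4kB^2}\Big). \]
\end{lemma}
\begin{proof}
The terms in each residue class modulo $k+1$ are martingale differences. By H\"older's inequality over the classes and Hoeffding's lemma, the sum has moment generating function at most $\exp(t^2(k+1)B^2N/2)$. Apply Markov's inequality and optimize over $t$.
\end{proof}

\section{The cost of self-avoidance}\label{sec:soft}
This section shows that self-avoidance costs at least $\eps^{-1}\int W_M(m_x)\,dx$, in addition to the cost of any bounded tilt. The box plays no role here, and $T$ is an arbitrary large length.

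\begin{proposition}\label{prop:soft}
Let $M,A\ge1$ and $\kappa\in(0,1)$. There is $\eta_0>0$ such that the following holds for every $\eta\le\eta_0$ and $K\ge1$, once $\eps$ is sufficiently small and $T$ sufficiently large. There is an event $\cG$ such that, for every state $z$ and every test function with $|\nabla_u\psi|\le K$, we have $\Pb_z(\cG^c)\le3e^{-AT}$ and
\[ \E_z\left[\one_\cG\,\one\{\gamma|_{[0,T]}\text{ is $\eps$-self-avoiding}\}\,\cE_T(\psi)\exp\Big(\frac1\eps\int W_M(m_x)\,dx\Big)\right]\le e^{C\kappa T}. \]
\end{proposition}

The proof uses two lags $s,s'$, a cutoff $L$ and a step length $\delta$. We choose the parameters in the following order, with $s,s',\delta$ negative powers of two:
\[ s\le\frac{\kappa^2}{128AM^2},\qquad \kappa_1=\frac{\kappa}{M\|p_s\|_\infty},\qquad L\text{ large},\qquad s'\le\min\Big\{s,\frac{\kappa^2}{8A(L+1)^2}\Big\}. \]
Next we take $\eta$ small. Given $K$, we then take $\delta$ small, and finally $\eps$ small. Put
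\[ \theta=\delta^{1/3},\qquad k=s/\delta,\qquad k'=s'/\delta,\qquad N=\lfloor T/\delta\rfloor. \]
Let $z_n=(y_n,u_n)=X_{n\delta}$, and let $\cF_n$ be generated by the chain up to time $n\delta$. The $n$th \emph{segment} is $S_n=\gamma[n\delta,(n+1)\delta]$, for $0\le n<N$. A curve of length $\delta$ is \emph{straight} if its tangent stays within $\theta$ of its initial value. A free curve is straight with probability tending to $1$ as $\delta\to0$.

We measure the effect of a segment by means of \emph{probes}, which are curves $\omega$ of length $\delta$. Write $z(\omega)$ for the initial state of a probe. Let $H_j$ be the set of probes for which $\omega[\theta\delta,\delta]$ collides with $S_j$. When $\Pi$, $\Pb_z$ or $\E_z$ is applied to probes, the chain is held fixed. By Lemma \ref{lem:volume},
\begin{equation}\label{eq:H}
 \Pi(H_j)\le C\eps\delta^2,\qquad \sup_z\Pb_z(H_j)=O_\delta(\eps).
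\end{equation}

We now define, by induction on $j$, whether $j$ is \emph{good} and a weight $\alpha_j\in[0,1]$. Given the earlier weights, put
\[ N_j=\sum_{i<j}\alpha_i\one_{H_i},\qquad \Phi_j(z)=\E_zN_j,\qquad D_j(\omega)=\min\Big\{1,\ N_j(\omega)+\frac{\Phi_j(z(\omega))}{L\delta}\Big\}. \]
The function $D_j$ measures how much a probe is shielded by earlier segments. Declare $j$ good if $S_j$ is straight and
\begin{equation}\label{eq:good}
 \int_{H_j}D_j\,d\Pi\le\kappa_1\eps\delta^2.
\end{equation}
Let $a_j(x)=\eps\delta\chi(x-y_j)$. Write $j\in J(x)$ if $j$ is good and the sum of $a_i(x)$ over good $i<j$ is less than $M$. Thus $J(x)$ accounts for the first $M$ units of good mass at $x$. Set
\[ w_j(y)=\int\chi(x-y)\chi(x-y_j)\one\{j\in J(x)\}\,dx,\qquad \alpha_j=\int w_j(y)\,dy. \]
These quantities are $\cF_{j+1}$-measurable. For small $\eps$ we have $\sum_{j\in J(x)}a_j(x)\le\frac32M$ for all $x$. Integrating in $x$ gives
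\begin{equation}\label{eq:mass}
 \eps\delta\sum_{j:\,|y_j-y|\le3}\alpha_j\le CM\qquad\text{for every }y\in\R^3.
\end{equation}

The first step rules out bundles.

\begin{lemma}\label{lem:good}
With probability at least $1-e^{-AT}$, all but $3\kappa N/M$ of the indices are good.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:lag} and the choice of $s$, it suffices to show for $j\ge k$ that
\[ \Pb(j\text{ is not good}\mid\cF_{j-k})\le\kappa/M. \]
We bound the conditional expectation of the left side of \eqref{eq:good}, separating old and recent segments.

The segments $i<j-k$ are known at the time of conditioning. A given probe belongs to $H_j$ with conditional probability at most $C\|p_s\|_\infty\eps\delta^2$, and can do so only if it starts within distance $2$ of $y_{j-k}$. Over such probes, $N_{j-k}$ and $\Phi_{j-k}(z(\omega))$ have the same $\Pi$-integral, which is at most $CM\delta$ by \eqref{eq:H} and \eqref{eq:mass}. The old segments therefore contribute at most
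\[ CM\|p_s\|_\infty(\delta+1/L)\,\eps\delta^2. \]

By \eqref{eq:H}, the $k$ recent segments contribute $O_\delta(\eps^2)$ through $\Phi_j$. Through $N_j$, a recent segment $i$ contributes at most $\E[\Pi(H_i\cap H_j)\mid\cF_{j-k}]$. By Euclidean invariance this is a constant depending only on $j-i$, and we claim that it is $o(\eps)$.

If $\omega\in H_j$, then $|\omega(r)-\gamma(t)|\le3\eps$ on a set of $(r,t)\in[0,\delta]\times[j\delta,(j+1)\delta]$ of area at least $\eps^2$. Integrating over the position $\omega(r)$ gives
\[ \E\,\Pi(H_i\cap H_j)\le C\eps\iint\Pb\big(\dist(\gamma(t)+\omega-\omega(r),\,S_i)\le4\eps\big)\,dr\,dt, \]
where $\omega$ is now an independent free curve with uniform initial tangent. For $t$ in the interior of its range, $\gamma(t)\notin S_i$ almost surely. The two free curves which leave $\gamma(t)$ then miss $S_i$ almost surely. The integrand tends to $0$ with $\eps$, which proves the claim.

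By Markov's inequality, \eqref{eq:good} fails with conditional probability at most
\[ CM\|p_s\|_\infty(\delta+1/L)/\kappa_1+o(1). \]
This is below $\kappa/(2M)$ for large $L$, small $\delta$ and small $\eps$. The same bound holds for the probability that $S_j$ is not straight.
\end{proof}

Next we introduce two collision rates,
\[ h_n(z)=\frac1\delta\sum_{j<n}\alpha_j\E_z\big[\one_{H_j}(1-D_j)\big],\qquad \tilde h_n(y,v)=2\eps\delta\sum_{j<n}w_j(y)|v\times u_j|. \]
Both functions are $\cF_n$-measurable. The first bounds the true collision rate from below. Indeed $1-D_j\le\prod_{i<j}(1-\alpha_i\one_{H_i})$, and the resulting sum telescopes to give
\begin{equation}\label{eq:hazard}
 \delta h_n(z)\le\Pb_z\Big(\bigcup_{j<n}H_j\Big).
\end{equation}
The terms of $h_n(z)$ vanish once $\Phi_j(z)\ge L\delta$, so $h_n\le L+1$ by \eqref{eq:H}. The bound on $\sum_{j\in J(x)}a_j(x)$ gives $\tilde h_n\le3M$. The two rates agree after averaging.

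\begin{lemma}\label{lem:average}
For every $n$ and every state $z'$,
\[ \int p_s(z',z)\big(\tilde h_n(z)-h_n(z)\big)\,dz\le C\kappa,\qquad \int p_{s'}(z',z)h_n(z)\,dz\le4M. \]
\end{lemma}
\begin{proof}
Let $p$ be $p_s(z',\cdot)$ or $p_{s'}(z',\cdot)$, and put
\[ \Omega=2\eps\delta\sum_{j<n}\alpha_j\int p(y_j,v)|v\times u_j|\,d\sigma(v). \]
Only indices with $y_j$ within distance $3$ of the position of $z'$ contribute to the sums in this proof. By \eqref{eq:mass}, all error terms below are therefore uniform in $n$, $z'$, $\eps$ and the chain.

The function $w_j$ has integral $\alpha_j$ and is supported within $2\eta$ of $y_j$. Uniform continuity of $p$ gives $|\int p\tilde h_n-\Omega|\le\kappa/2$ when $\eta$ is small. This determines $\eta_0$.

If $\alpha_j>0$, then $S_j$ is straight. For a straight probe with initial tangent $v$, the starting points which place it in $H_j$ lie within $3\delta$ of $y_j$. By Lemma \ref{lem:volume}, they have volume $2\eps\delta^2(|v\times u_j|+O(\sqrt\theta))$. For any other probe the volume is at most $C\eps\delta^2$, and these probes have vanishing probability as $\delta\to0$. Hence, for small $\delta$,
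\[ \Omega'=\frac1\delta\sum_{j<n}\alpha_j\int_{H_j}p(z(\omega))\,d\Pi(\omega) \]
satisfies $|\Omega'-\Omega|\le\kappa/2$. Finally, \eqref{eq:good} and \eqref{eq:mass} give
\[ 0\le\Omega'-\int ph_n\le CM\kappa_1\|p\|_\infty. \]
The upper bound here proves the first assertion. The lower bound, together with $\tilde h_n\le3M$, proves the second.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:soft}]
For $k\le n<N$ let
\[ \xi_n=h_{n-k}(z_n),\qquad \xi_n'=\E[\xi_n\mid\cF_{n-k'}],\qquad \tilde\xi_n=\tilde h_{n-k}(z_n), \]
and let these be zero for $n<k$. By Lemma \ref{lem:average}, $0\le\xi_n'\le4M$ and $\E[\tilde\xi_n-\xi_n'\mid\cF_{n-k}]\le C\kappa$. Apply Lemma \ref{lem:lag} with $a=\kappa$, first to $-\xi_n$ with lag $k'$ and then to $\tilde\xi_n-\xi_n'$ with lag $k$. Outside an event of probability $2e^{-AT}$,
\begin{equation}\label{eq:sums}
 \delta\sum_n\tilde\xi_n\le\delta\sum_n\xi_n+C\kappa T.
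\end{equation}
Let $\cG$ be the event that \eqref{eq:sums} and the conclusion of Lemma \ref{lem:good} both hold.

We compare the left side of \eqref{eq:sums} with the energy. Let
\[ m_x'=\sum_{j\text{ good}}a_j(x)\dirac_{u_j},\qquad m_x''=\sum_{j\in J(x)}a_j(x)\dirac_{u_j}. \]
Since $J(x)$ is an initial segment of the good indices,
\[ \delta\sum_n\tilde h_n(z_n)=\frac2\eps\int\sum_{j\in J(x)}\sum_{n>j}a_j(x)a_n(x)|u_j\times u_n|\,dx\ \ge\ \frac1\eps\int Q(m_x'',m_x')\,dx. \]
Either $m_x''=m_x'$ or $|m_x''|\ge M$, and in both cases $Q(m_x'',m_x')\ge W_M(m_x')$. Good segments are straight, so on $\cG$ we have
\[ \int\|m_x-m_x'\|\,dx\le\eps\delta\Big(\frac{3\kappa N}M+1\Big)+C\Big(\theta+\frac\delta\eta\Big)\eps T\le\frac{4\kappa\eps T}M. \]
Moreover $0\le\tilde h_n-\tilde h_{n-k}\le2\eps s\|\chi\|_\infty$, and the terms $n<k$ contribute at most $3Ms$ to $\delta\sum\tilde h_n(z_n)$. As $W_M$ is $2M$-Lipschitz, we conclude that
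\begin{equation}\label{eq:energy}
 \frac1\eps\int W_M(m_x)\,dx\le\delta\sum_n\xi_n+C\kappa T\qquad\text{on }\cG.
\end{equation}

It remains to use self-avoidance. Let $U_n$ be the event that the $n$th segment, regarded as a probe, lies in $\bigcup_{j<n-k}H_j$. No $U_n$ occurs for an $\eps$-self-avoiding chain, while $\Pb(U_n\mid\cF_n)\ge\delta\xi_n$ by \eqref{eq:hazard}. Let $G_n=\cE_{(n+1)\delta}(\psi)/\cE_{n\delta}(\psi)$. The quadratic variation over one step is at most $K^2\delta$, so for small $\delta$,
\[ \Pb(G_n<1-\theta\mid\cF_n)\le e^{-\theta^2/(8K^2\delta)}\le\delta^2. \]
Using $\E[G_n\mid\cF_n]=1$ and $\xi_n\le L+1$, we obtain
\[ \E[G_n\one_{U_n^c}\mid\cF_n]\le1-(1-\theta)(\delta\xi_n-\delta^2)\le e^{-\delta\xi_n+\kappa\delta}. \]
Iterating gives
\[ \E_z\Big[\cE_T(\psi)\,e^{\delta\sum_n\xi_n}\prod_n\one_{U_n^c}\Big]\le e^{\kappa T}. \]
Together with \eqref{eq:energy}, this proves the proposition.
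\end{proof}

\section{Analysis of the variational problem}\label{sec:var}
We first show that truncating the energy does not change the optimizers, and that they are stable.

\begin{proposition}\label{prop:stability}
Let $\lambda,\zeta>0$. The set $\cM_\lambda$ is nonempty and compact. There are $M\ge1$ and $\beta>0$ such that every finite positive measure $m$ satisfies
\[ I(m)+W_M(m)\ge\lambda|m|-F^*(\lambda)+\beta\big(\dist(m,\cM_\lambda)-\zeta\big)_+. \]
\end{proposition}
\begin{proof}
The minimum of $I+Mq$ over probability measures tends to infinity with $M$. Otherwise a subsequential limit of minimizers would have finite $I$ and be supported on two antipodal points. By homogeneity, we may choose $M$ so that $I(m)+Mq(m)\ge(\lambda+1)|m|$ for all $m$.

In particular, $I(m)+Q(m)\ge(\lambda+1)|m|$ when $|m|\ge M$. Hence $\cM_\lambda$ is nonempty and compact, and its elements have mass at most $M$. Testing with $(2\lambda/\pi)\sigma$ shows that $F^*(\lambda)\ge\lambda^2/\pi>0$.

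Let $d(m)=I(m)+W_M(m)-\lambda|m|+F^*(\lambda)$. If $W_M(m)=Mq(m)$, then $d(m)\ge|m|+F^*(\lambda)$, while $\dist(m,\cM_\lambda)\le|m|+M$. Otherwise $|m|<M$ and $d(m)=I(m)+Q(m)-\lambda|m|+F^*(\lambda)$. This last expression is nonnegative and lower semicontinuous, and it vanishes only on $\cM_\lambda$. It is therefore bounded away from zero on the compact set $\{|m|\le M,\ \dist(m,\cM_\lambda)\ge\zeta\}$. In both cases a small $\beta$ suffices.
\end{proof}

The proof also shows that the masses in $\cM_\lambda$ are locally bounded in $\lambda$. By lower semicontinuity, limits of maximizers as $\lambda'\to\lambda$ lie in $\cM_\lambda$.

To locate the transition we need the classical expansion of Onsager's kernel; see \cite{KR78}.

\begin{fact}\label{fact:kernel}
The operator with kernel $|u\times v|$ on $L^2(\sigma)$ has eigenvalue $\pi/4$ on constants and $0$ on spherical harmonics of odd degree. On harmonics of degree $2j\ge2$ its eigenvalue is
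\[ -\frac{\pi\,(2j-3)!!\,(2j-1)!!}{2^{2j+2}\,j!\,(j+1)!}. \]
This equals $-\pi/32$ for $j=1$, and its absolute value decreases in $j$.
\end{fact}

\begin{lemma}\label{lem:gap}
There are $0<c_0<c_1<24/\pi$ and $q_0<\pi/4$ with the following properties. For $c\le c_0$ the only minimizer in \eqref{eq:KS} is $f=1$. We have $\varphi(c_1)<\pi c_1/4$. For every $c$, each nonconstant minimizer satisfies $Q(f)\le q_0$.
\end{lemma}
\begin{proof}
Let $Y(u)=(3u_3^2-1)/2$. Then $\Delta Y=-6Y$, $\int Y^2d\sigma=1/5$ and $\int Y^3d\sigma=2/35$. For $f=1+tY$,
\[ I(f)=\frac{3t^2}{20}-\frac{3t^3}{140}+O(t^4),\qquad Q(f)=\frac\pi4-\frac{\pi t^2}{160}. \]
At $c=24/\pi$ the quadratic terms cancel, and a small $t>0$ beats the constant density. By continuity it does so at some $c_1<24/\pi$ as well.

By Fact \ref{fact:kernel}, $\nu(g)=(-Q(g,g))^{1/2}$ is a seminorm on functions of mean zero. It satisfies $\nu(g)\le\|g\|_1$, and $Q(f)=\pi/4-\nu(f-1)^2$. Write $\sqrt f=a+g$, where $0\le a\le1$ and $g$ has mean zero. Since $I(f)=\frac12\|\nabla g\|_2^2$, expansion in harmonics gives $\|g\|_2^2\le I(f)$ and $\nu(g)^2\le\pi I(f)/96$. As $f-1=2ag+(g^2-\|g\|_2^2)$, it follows that
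\[ \nu(f-1)\le\sqrt{\pi I(f)/24}+2I(f). \]
A nonconstant minimizer at concentration $c$ has $0<I(f)\le c\,\nu(f-1)^2$. Therefore
\begin{equation}\label{eq:gap}
 2\sqrt{I(f)}\ge c^{-1/2}-\sqrt{\pi/24}.
\end{equation}
Since also $I(f)\le\pi c/4$, this is impossible for small $c$. For $c\le c_1$, inequality \eqref{eq:gap} bounds $I(f)$ away from zero, and hence also $\nu(f-1)^2\ge I(f)/c_1$. This gives $q_0$ in the range $c\le c_1$.

Finally, let $f$ be a minimizer at $c>c_1$ and $f_1$ a minimizer at $c_1$. Adding the two optimality inequalities gives $Q(f)\le Q(f_1)\le q_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:transition}]
Rescaling $m$ by $\lambda$, we find
\begin{equation}\label{eq:scaling}
 \lambda^{-2}F^*(\lambda)=\max_m\big(|m|-Q(m)-I(m)/\lambda\big).
\end{equation}
This is continuous and nondecreasing in $\lambda>0$. It is at least $1/\pi$, with equality exactly when $\cM_\lambda$ contains a multiple of $\sigma$. That multiple must be $(2\lambda/\pi)\sigma$.

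Any $m\in\cM_\lambda$ has $\varphi(|m|)<\lambda$, because $F^*(\lambda)>0$. As $\varphi$ is nondecreasing, equality holds for $\lambda\le\varphi(c_0)$. It fails for $\lambda=\pi c_1/2$. Hence equality holds precisely on an interval $(0,\lambda_*]$, and $c_I=2\lambda_*/\pi<24/\pi$. If some $\lambda<\lambda_*$ had a maximizer with $I>0$, then \eqref{eq:scaling} would exceed $1/\pi$ at $\lambda_*$. This proves (2).

For $m\in\cM_\lambda$, optimality among the multiples of $m$ gives $\lambda|m|-I(m)=2Q(m)$, that is,
\begin{equation}\label{eq:virial}
 Q(m)=F^*(\lambda).
\end{equation}
By Lemma \ref{lem:gap}, every maximizer which is not a multiple of $\sigma$ has $Q(m)\le q_0|m|^2$. This covers all maximizers for $\lambda>\lambda_*$. Letting $\lambda\downarrow\lambda_*$ produces such an element of $\cM_{\lambda_*}$. Thus $\cM_{\lambda_*}\setminus\{c_I\sigma\}$ is nonempty and compact. By \eqref{eq:virial}, its least mass $c_N$ satisfies $q_0c_N^2\ge\pi c_I^2/4$, so $c_N>c_I$. This proves (3).

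The supporting line of slope $\lambda\le\lambda_*$ touches $F$ at $2\lambda/\pi$, and the one of slope $\lambda_*$ also touches it at $c_N$. This proves (1).

For (4), masses in $\cM_\lambda$ tend to infinity by \eqref{eq:virial}, and $Q(m)/|m|^2\le\varphi(|m|)/|m|$. The last ratio tends to $0$ because there are smooth densities with arbitrarily small $Q$.
\end{proof}

\section{Construction of self-avoiding chains}\label{sec:lower}
In this section we prove the lower bound on the partition function.

\begin{proposition}\label{prop:lower}
For every $c>0$, as $\eps\to0$ and $R\to\infty$,
\[ \Pi(\cS)\ge\exp\big(-(F^{**}(c)+o(1))R^3/\eps\big). \]
\end{proposition}

The first lemma says that the Poisson estimate is a lower bound for a repulsive gas with few triangles. Its proof adapts Shearer's greedy argument for triangle-free graphs \cite{She83}.

\begin{lemma}\label{lem:greedy}
Let $\mu$ be a probability measure, and let $g=g_n$ be symmetric kernels with values in $[0,1]$. Suppose that, as $n\to\infty$,
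\[ \sup_B\int g(B,B')\,d\mu(B')=O(1/n),\qquad \int g(B_1,B_2)g(B_1,B_3)g(B_2,B_3)\,d\mu^3=o(n^{-2}). \]
Then
\[ \log\int\prod_{i<j\le n}\big(1-g(B_i,B_j)\big)\,d\mu^n\ge-\frac{n^2}2\int g\,d\mu^2-o(n). \]
\end{lemma}
\begin{proof}
Given $B_1,\dots,B_k$, write $\prod_{i\le k}(1-g(B_i,\cdot))\,\mu=v_k\mu_k$ with $\mu_k$ a probability measure, and sample $B_{k+1}$ from $\mu_k$. The integral to be estimated equals $\E\prod_{k<n}v_k$. Put
\[ d_k(B)=\int g(B,\cdot)\,d\mu_k,\qquad e_k=\int d_k\,d\mu_k, \]
so that $v_{k+1}=v_k(1-d_k(B_{k+1}))$.

Fix $v\in(0,1)$ and let $\tau$ be the first $k$ with $v_k<v$. For $k<\tau$ we have $\mu_k\le\mu/v$, so $d_k=O(1/n)$. Writing $B=B_{k+1}$,
\begin{align*}
 (1-d_k(B))^2e_{k+1}=e_k&-2\int g(B,B')d_k(B')\,d\mu_k(B')\\
 &+\iint g(B,B')g(B,B'')g(B',B'')\,d\mu_k(B')\,d\mu_k(B'').
\end{align*}
The last two terms are $O(n^{-2})$. Averaging over $B$ and using the Cauchy--Schwarz inequality,
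\[ \E[e_{k+1}\mid B_1,\dots,B_k]=e_k+2e_k^2-2\int d_k^2\,d\mu_k+o(n^{-2})\le e_k+o(n^{-2}). \]
It follows for $k\le n$ that $\E e_{k\wedge\tau}\le e_0+o(1/n)$, and hence that $\E[-\log v_{k\wedge\tau}]\le ke_0+o(1)$.

By Markov's inequality, $\varpi=\Pb(\tau>n)\ge1-(ne_0+o(1))/\log(1/v)$. Jensen's inequality on the event $\{\tau>n\}$ gives
\[ \log\E\prod_{k<n}v_k\ge\log\varpi-\frac{n^2e_0/2+o(n)}\varpi. \]
Since $ne_0=O(1)$, we may let $n\to\infty$ and then $v\to0$.
\end{proof}

We also need to guide the free chain along a prescribed route.

\begin{lemma}\label{lem:guide}
Let $f$ be an even probability density with $I(f)<\infty$, let $\kappa>0$, and let $b$ be sufficiently large. Suppose that $|y-y'|\le1$ and that the chain starts in $B(y,1)$, with any tangent. Then, with probability at least $e^{-b(I(f)+\kappa)}$,
\[ \gamma(b)\in B(y',1)\qquad\text{and}\qquad\Big\|\frac1b\int_0^b\dirac_{u(t)}\,dt-f\Big\|\le\kappa. \]
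\end{lemma}
\begin{proof}
Fix a small $\vartheta>0$, and put $j=\lceil\vartheta b\rceil$ and $b'=b-jt_0$. The occupation measure of spherical Brownian motion satisfies the large deviation principle with rate $I$, uniformly in the starting point \cite{DV75}. So with probability at least $e^{-bI(f)-o(b)}$, the normalized occupation measure on $[0,b']$ is within $\vartheta/2$ of $f$. Since $f$ is even, this implies $|\gamma(b')-\gamma(0)|\le\vartheta b/2$, and hence $|\gamma(b')-y'|\le j$.

By Lemma \ref{lem:density}, the chain then follows a sequence of $j$ unit balls to $B(y',1)$ with probability at least $p_0^j$. This changes the normalized occupation measure by at most $2jt_0/b$. Take $\vartheta$ small in terms of $\kappa$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lower}]
Let $\lambda$ be a supporting slope of $F^{**}$ at $c$. It is positive by Theorem \ref{thm:transition}, and $c$ lies between the one-sided derivatives of $F^*$ at $\lambda$. These derivatives are masses of elements of $\cM_\lambda$, as one sees by taking limits of maximizers. So $(c,F^{**}(c))$ is a convex combination of two points of the form
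\[ \big(a,\ aI(f)+a^2Q(f)\big),\qquad af\in\cM_\lambda. \]
We may take $f$ even, because symmetrization preserves $Q$ and does not increase $I$.

Fix a small $\kappa>0$, and take $b$ from Lemma \ref{lem:guide} for both densities. We choose in turn large integers $r$ and $\ell$ and a large length $L$, and then let $\eps\to0$. In this proof $C$ may depend on the two pairs $(a,f)$. The constant $C_\ell$ may depend on everything except $L$, $\eps$ and $R$.

Place a grid of $\lfloor R/\ell\rfloor^3$ cubic \emph{tiles} of side $\ell$ in $\Lambda$, and order them so that consecutive tiles share a face. Assign one of the two pairs $(a,f)$ to each tile, in proportions converging to those of the convex combination.

\smallskip
\emph{Step 1: one strand.} Consider the tile $[0,\ell]^3$ with its pair $(a,f)$. Its \emph{hub} is the point $(4r,4r,4r)$ and its \emph{bulk} is $\Z^3\cap[10r,\ell-10r]^3$. Choose a lattice walk $x_0,\dots,x_h$, with pauses allowed, as follows. It goes from the hub to the nearest corner of the bulk in $18r$ steps. It then runs many times forwards and backwards along a Hamiltonian path of the bulk, visiting each site twice per round. Finally it returns to the hub in $18r$ steps. Put $L=hb$. We make $L$ large by increasing the number of rounds.

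Start a chain of length $L$ at the hub, with a uniform tangent. Condition each of its $h$ blocks of length $b$ on the event of Lemma \ref{lem:guide} for the corresponding pair $x_j,x_{j+1}$.

For a curve $B$, let $B^+$ be obtained by prolonging both ends by independent free chains of length $D=(\ell+2r)t_0$. The prolonged curve is almost surely simple and $C^1$, and hence is $\eps$-self-avoiding for all small $\eps$. So there is $\eps_1>0$ such that, with probability at least $1/2$, our curve $B$ satisfies
\begin{equation}\label{eq:self}
 \Pb(B^+\text{ is $\eps$-self-avoiding for all }\eps\le\eps_1\mid B)\ge1-1/L.
\end{equation}
Condition on this as well. Finally, translate the curve by an independent vector with density $\phi=(r/2)^{-3}\chi_1(2\cdot/r)$, which is at most $1$ for large $r$. Call the result a \emph{strand}. Its law $\mu$ does not depend on $\eps$, and on curves of length $L$,
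\begin{equation}\label{eq:mu}
 \Pi\ge\tfrac12e^{-L(I(f)+\kappa)}\mu.
\end{equation}
The $j$th block of a strand stays within $r$ of $x_j$, so the strand lies in $[3r,\ell-3r]^3$. Its first and last $18r$ blocks are its \emph{tails}. The remaining blocks lie in $[9r,\ell-9r]^3$.

Let $w$ be the density of the difference of two independent translations. Subdivide two strands into short arcs and apply Lemma \ref{lem:volume}(b), using part (a) for domination. This gives
\[ \limsup_{\eps\to0}\frac1\eps\mu^2(B,B'\text{ collide})\le2\,\E\iint w(\gamma(s)-\tilde\gamma(t))\,|u(s)\times\tilde u(t)|\,ds\,dt, \]
where $\gamma,\tilde\gamma$ are the curves before translation. Let $w^+(x)$ be the supremum of $w$ on $B(x,2b+2)$. The blocks $j,j'$ contribute at most $b^2(Q(f)+2\kappa)w^+(x_j-x_{j'})$ to the double integral. For large $r$ we have $\sum_{x\in\Z^3}w^+(x)\le1+\kappa$. For large $\ell$ and $L$, no site is visited more than $(1+\kappa)h/\ell^3$ times. Hence, for small $\eps$,
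\begin{equation}\label{eq:pair}
 \mu^2(B,B'\text{ collide})\le2\eps L^2\ell^{-3}(Q(f)+C\kappa).
\end{equation}

\smallskip
\emph{Step 2: many strands in one tile.} Let $\mathsf t(B,B')$ be the probability that the prolonged tails of $B$ collide with the prolonged tails of $B'$, given the two strands. The prolonged tails have length at most $C_\ell$, so $\int\mathsf t\,d\mu^2\le C_\ell\eps$. We apply Lemma \ref{lem:greedy} with
\[ n=\Big\lceil\frac{(1+3\kappa)a\ell^3}{\eps L}\Big\rceil,\qquad 1-g(B,B')=\one\{B,B'\text{ do not collide}\}\,e^{-L^{3/2}\mathsf t(B,B')}. \]
The exponential factor will keep the ends of the strands from crowding together. We have
\[ g(B,B')\le(1+L^{3/2})\,\Pb(B^+,B'^+\text{ collide}\mid B,B'). \]
The first hypothesis of the lemma thus follows from Lemma \ref{lem:volume}(a).

For the second, let $\Gamma_1,\Gamma_2,\Gamma_3$ be independent strands, each with two independent pairs of prolongations attached. Parametrize each by arclength on a finite union of intervals. We must show that they collide pairwise with probability $o(\eps^2)$. If they do, then on a set of $(s,t,s',t')$ of measure at least $\eps^4$,
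\[ |\Gamma_1(s)-\Gamma_2(t)|\le3\eps,\qquad|\Gamma_1(s')-\Gamma_3(t')|\le3\eps, \]
and consequently
\begin{equation}\label{eq:triangle}
 \dist\Big(\Gamma_1(s)-\Gamma_1(s'),\ \big(\Gamma_3-\Gamma_3(t')\big)-\big(\Gamma_2-\Gamma_2(t)\big)\Big)\le7\eps.
\end{equation}
Event \eqref{eq:triangle} does not depend on the translations. Integrating over the translations of $\Gamma_2$ and $\Gamma_3$, we bound the probability in question by $C\eps^2$ times the integral of the probability of \eqref{eq:triangle} over $(s,t,s',t')$. The difference set in \eqref{eq:triangle} is compact, has volume zero, and is independent of $\Gamma_1$. By Lemma \ref{lem:density}, $\Gamma_1(s)-\Gamma_1(s')$ has a density for almost all $(s,s')$. Dominated convergence gives the hypothesis.

Let $Y$ be the integral in Lemma \ref{lem:greedy}. By \eqref{eq:pair},
\[ -\log Y\le\frac{\ell^3}\eps\big(a^2Q(f)+C\kappa+C_\ell L^{-1/2}+o(1)\big). \]
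In particular $Y\ge e^{-CnL}$ for large $L$. Configurations with $\sum_{i<j}\mathsf t(B_i,B_j)>nL^{-1/4}$ contribute at most $e^{-nL^{5/4}}\le Y/2$. In any other configuration, at most $2nL^{-1/8}\le\kappa n$ indices $i$ violate
\begin{equation}\label{eq:load}
 \sum_{j\ne i}\mathsf t(B_i,B_j)\le L^{-1/8}.
\end{equation}
Put $n'=\lceil(1-\kappa)n\rceil$. Call a list of $n'$ strands \emph{admissible} if no two collide and all satisfy \eqref{eq:load}. A union bound over subsets of size $n'$ gives
\begin{equation}\label{eq:admissible}
 \mu^{n'}(\text{admissible})\ge2^{-n-1}Y.
\end{equation}

\smallskip
\emph{Step 3: joining the strands.} Take an admissible list in each tile, and enumerate all strands as $B_1,\dots,B_{\mathcal N}$ in the order of the tiles. Then $\mathcal N\le CR^3/(\eps L)$. Let $U$ be the set of points of $\Lambda$ with at least two coordinates in $[2r,6r]$ modulo $\ell$. A curve in $U$ can collide with a strand only along its tails.

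Let $z$ be the final state of $B_i$ and $z'$ the initial state of $B_{i+1}$. Their positions are within $r$ of the hubs of equal or adjacent tiles. The line segment between them has length at most $\ell+2r$, and its $r$-neighborhood lies in $U$. Apply Lemma \ref{lem:density} along unit balls centered on this segment, with $r\ge t_0+1$. It shows that $p_D(z,z')$ times the probability that the bridge from $z$ to $z'$ stays in $U$ is at least $p_*=p_0^{\ell+2r}$. Let the $i$th \emph{link} be this bridge conditioned to stay in $U$, and sample the links independently.

By the Markov property and reversal, each of the following has density at most $\|p_{D/3}\|_\infty/p_*\le C_\ell$:
\begin{itemize}
\item the first two thirds of the link, relative to a free prolongation of $B_i$;
\item the last two thirds, relative to a free backward prolongation of $B_{i+1}$;
\item the first and last thirds jointly, relative to two independent such prolongations.
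\end{itemize}
Put $\mathsf t_{ij}=\mathsf t(B_i,B_j)$ for $i\ne j$, and $\mathsf t_{ii}=1/L$. Let $E_i$ be the event that link $i$ violates self-avoidance with itself or with a strand. Let $E_{ij}$ be the event that distinct links $i$ and $j$ collide. The three density bounds and \eqref{eq:self} give
\begin{equation}\label{eq:LLL}
 \Pb(E_i)+\sum_{j\ne i}\Pb(E_{ij})\le C_\ell\sum_j(\mathsf t_{ij}+\mathsf t_{i+1,j}).
\end{equation}

Strands in the same tile are controlled by \eqref{eq:load}. If $B_i$ and $B_j$ lie in different tiles, a collision must involve a prolongation after its first unit of length. Thus $\mathsf t_{ij}\le C_\ell\eps$ by Lemma \ref{lem:volume}(a). Only $C_\ell/(\eps L)$ strands are within reach of $B_i^+$. So the right side of \eqref{eq:LLL} is at most $C_\ell L^{-1/8}\le1/8$.

We apply the asymmetric local lemma \cite[Lemma 5.1.1]{AS16}, giving each event $E$ the weight $2\Pb(E)$. Each event depends on at most two links, so the weights of its neighbors sum to at most $1/2$. Hence no bad event occurs with probability at least $\prod_E(1-2\Pb(E))\ge e^{-\mathcal N}$.

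When no bad event occurs, the strands and links form one $\eps$-self-avoiding curve in $\Lambda$. Its length exceeds $T$ for large $R$, since $n'L\ge(1+\kappa)a\ell^3/\eps$ in every tile. Its initial part therefore lies in $\cS$. By the Markov property, $\Pi$ on the whole curve is the product of a copy of $\Pi$ for each strand and, for each link, $p_D(z,z')$ times the bridge law. Combining \eqref{eq:mu} and \eqref{eq:admissible},
\[ -\log\Pi(\cS)\le C_\ell\mathcal N+\sum_{\text{tiles}}\frac{\ell^3}\eps\big(aI(f)+a^2Q(f)+C\kappa+C_\ell L^{-1/2}+o(1)\big). \]
For large $L$ this is at most $(F^{**}(c)+C\kappa+o(1))R^3/\eps$. As $\kappa$ was arbitrary, the proposition follows.
\end{proof}

\section{Proof of the main theorems}\label{sec:main}
It remains to extract the entropy term from the tilts $\cE_T(\psi)$, which we do by the method of Donsker and Varadhan \cite{DV75}. The point is that the transport term $u\cdot\nabla_y\psi$ contributes nothing at the optimal test function. Let $P_\tau=e^{\tau\Delta/2}$ be the heat semigroup on $\Sp$. We regularize \eqref{eq:local} by setting
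\[ b_x=1+|m_x|,\qquad\rho_x=P_\tau m_x+\tau b_x. \]
Then $\rho_x$ is a smooth positive density, and for $\tau\le1$,
\begin{equation}\label{eq:regular}
 \|\rho_x-m_x\|\le C\sqrt\tau\,b_x.
\end{equation}

\begin{lemma}\label{lem:entropy}
Let $\eta,\kappa\in(0,1)$, and let $\tau$ be sufficiently small in terms of them. There are $K$ and $C_1$ such that, for every $R\ge1$, there is a family $\Psi$ of at most $e^{C_1R^3}$ test functions with $|\nabla_u\psi|\le K$ and the following property. If $\eps\le1$ and $T$ is sufficiently large, independently of $R$, then every chain of length $T$ in $\Lambda$ satisfies
\[ \max_{\psi\in\Psi}\log\cE_T(\psi)\ge\frac1\eps\int I(\rho_x)\,dx-\kappa T. \]
\end{lemma}
\begin{proof}
Given the chain, define
\[ g_x=\log\frac{\rho_x}{\tau b_x},\qquad\psi(y,u)=\frac12\int\chi(x-y)\,P_\tau g_x(u)\,dx. \]
The heat kernel is at most $C/\tau$, so $0\le g_x\le C\log(1/\tau)$. Also $g_x=0$ when $m_x=0$. Hence $\psi$ is supported over $[-2,R+2]^3$, and its $C^3$ norm is at most a constant $K$ depending only on $\eta$ and $\tau$.

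Integration by parts on the sphere gives
\[ \eps\int_0^T\tfrac12\Delta_u\psi(X_t)\,dt=\frac14\iint\rho_x\,\Delta g_x\,d\sigma\,dx=-2\int I(\rho_x)\,dx. \]
The sphere has positive curvature, so $|\nabla P_\tau g|^2\le P_\tau|\nabla g|^2$. Together with Jensen's inequality, this gives
\[ \eps\int_0^T\tfrac12|\nabla_u\psi|^2(X_t)\,dt\le\frac18\iint\rho_x|\nabla g_x|^2\,d\sigma\,dx=\int I(\rho_x)\,dx. \]

The transport term is
\[ \eps\int_0^Tu\cdot\nabla_y\psi(X_t)\,dt=-\frac\eps2\iint\nabla\chi(x-\gamma(t))\cdot u(t)\,P_\tau g_x(u(t))\,dt\,dx. \]
Move the factor $u$ inside $P_\tau$, and then replace $P_\tau m_x$ by $\rho_x$. Each change costs at most $C\eta^{-1}\sqrt\tau\log(1/\tau)\,\eps T$. What remains is $-\frac12$ times
\[ \iint g_x(v)\,v\cdot\nabla_x\rho_x(v)\,d\sigma(v)\,dx=-\int\log b_x\ \nabla_x\cdot\Big(\int v\rho_x(v)\,d\sigma(v)\Big)\,dx. \]
Here we used that $\log(\rho_x/\tau)\,v\cdot\nabla_x\rho_x$ is the derivative of a compactly supported function of $x$. Since $\int v\rho_x\,d\sigma=e^{-\tau}\int u\,dm_x$ and $u=\gamma'$, the divergence on the right equals
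\[ e^{-\tau}\eps\big(\chi(x-\gamma(0))-\chi(x-\gamma(T))\big). \]
The remaining term is therefore at most $\eps\log(1+T\|\chi\|_\infty)$ in absolute value. For small $\tau$ and large $T$ we conclude that
\[ \log\cE_T(\psi)\ge\frac1\eps\int I(\rho_x)\,dx-\frac{\kappa T}2. \]

Finally, consider all test functions supported over $[-2,R+2]^3$ with $C^3$ norm at most $K$. Apply the Arzel\`a--Ascoli theorem over each unit cube. For any $\kappa'>0$, it yields a subfamily of size at most $e^{C_1R^3}$ which is $\kappa'$-dense in $C^2$, where $C_1$ depends only on $K$ and $\kappa'$. Replacing $\psi$ by a nearby member changes $\log\cE_T$ by at most $C(1+K)\kappa'(1+T)$. Take $\kappa'$ small.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:free} and \ref{thm:structure}]
Let $\lambda>0$ be a supporting slope at $c$, so that $F^{**}(c)=\lambda c-F^*(\lambda)$. Take $M$ and $\beta$ from Proposition \ref{prop:stability}, applied with $\zeta/4$. Choose $A\ge1$ with $Ac\ge F^{**}(c)+\beta\zeta$. Given $\kappa\in(0,1)$, take $\eta_0$ from Proposition \ref{prop:soft}, and let $\eta\le\eta_0$. Then take $\tau$ small, take $K$ and $\Psi$ from Lemma \ref{lem:entropy}, and take $\cG$ from Proposition \ref{prop:soft}.

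Define
\[ \mathcal H=\int_{\Lambda'}\big(I(\rho_x)+W_M(m_x)\big)\,dx. \]
Sum Proposition \ref{prop:soft} over $\psi\in\Psi$ and integrate over initial states in $\Lambda$. By Lemma \ref{lem:entropy},
\begin{equation}\label{eq:exp}
 \int_{\cS\cap\cG}e^{\mathcal H/\eps}\,d\Pi\le R^3e^{C_1R^3+C\kappa T},\qquad\Pi(\cS\setminus\cG)\le3R^3e^{-AT}.
\end{equation}
The factor $R^3e^{C_1R^3}$ is at most $e^{\kappa T}$ for small $\eps$, uniformly in $R\ge1$.

On $\cS$ we have $\int_{\Lambda'}|\rho_x|\,dx\ge cR^3$. We also have $\int_{\Lambda'}\|\rho_x-m_x\|\,dx\le C(1+c)\sqrt\tau R^3$, by \eqref{eq:regular}. Apply Proposition \ref{prop:stability} to each $\rho_x$, and use that $W_M$ is Lipschitz. For small $\tau$ and large $R$,
\[ \mathcal H\ge(F^{**}(c)-\kappa)R^3+\beta\int_{\Lambda'}\big(\dist(m_x,\cM_\lambda)-\zeta/4\big)_+\,dx. \]
Dropping the last term and using \eqref{eq:exp}, we get
\[ \Pi(\cS)\le\exp\Big(-\big(F^{**}(c)-C(1+c)\kappa\big)R^3/\eps\Big). \]
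Since $\kappa$ is arbitrary, this and Proposition \ref{prop:lower} prove Theorem \ref{thm:free}.

Now let $\mathcal B$ be the event in Theorem \ref{thm:structure}. On $\mathcal B$ the term we dropped is at least $\beta\zeta R^3/2$ for large $R$. Therefore
\[ \Pi(\cS\cap\mathcal B)\le\exp\Big(-\big(F^{**}(c)+\beta\zeta/2-C(1+c)\kappa\big)R^3/\eps\Big). \]
Fix $\kappa$ with $C(1+c)\kappa\le\beta\zeta/8$, and divide by the bound of Proposition \ref{prop:lower}. This proves Theorem \ref{thm:structure} with $\beta_0=\beta\zeta/4$.
\end{proof}

\section{Discussion: chains of bounded length}\label{sec:discussion}
Formula \eqref{eq:KS} is the prediction for chains much longer than their persistence length, and a single chain filling the box is the extreme case. Khokhlov and Semenov also proposed a free energy for solutions of chains whose length is comparable to the persistence length \cite{KS82}. Our theorems do not cover that setting.

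The length of the chain enters in an essential way in Lemma \ref{lem:entropy}. There the divergence of the tangent current is carried by the two ends of the chain, so it is negligible. This is what bounds the entropy below by an integral of local terms, and so reduces the problem to homogeneous phases. For chains of bounded length the ends have density of order $1/\eps$, and their contribution cannot be discarded. It would be interesting to know whether homogeneous phases remain optimal in that case, or whether a state modulated on the scale of the chain length can have lower free energy.

\end{document}
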